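\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Constructibility of de Rham cohomology\\ for de Rham local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{thm}{\bf\thethm}\ }
\newcommand{\pf}{\noindent{\sc Proof:} }
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\DdR}{D_{dR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
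\newcommand{\HH}{\mathbb{H}}

\begin{document}
\maketitle

\begin{abstract}
We prove that the connection attached to a de Rham $p$-adic local system has finite dimensional overconvergent de Rham cohomology on compact analytic domains of any dimension and any reduction. The local system may ramify along an analytic subset, and the direct image of the de Rham complex under tropicalization is piecewise linear. The main step is a constructibility theorem on the skeleton of a semi-stable pair.
\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $K$ be a finite extension of $\QQ_p$, with $|p|=p^{-1}$ and $v=-\log_p|.|$. A vector bundle with integrable connection on a compact $K$-analytic domain can have infinite dimensional de Rham cohomology, even if one computes with overconvergent forms. This happens already for $x\frac{d}{dx}-a$ on a closed annulus, for suitable Liouville numbers $a\in\ZZ_p$. So a finiteness theorem needs a hypothesis on the coefficients.

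On curves, such hypotheses are provided by the index theory of Christol and Mebkhout \cite{CM} and of Poineau and Pulita \cite{PP}. In higher dimension there are two basic results, both extending the finiteness of Monsky--Washnitzer cohomology (\cite{Ber}, \cite{Me}). Grosse-Kl\"onne \cite{GK2} allows arbitrary reduction, for the trivial connection; see \cite{Ve} for a motivic version. Kedlaya \cite{Ke1} allows any overconvergent $F$-isocrystal, and this covers smooth lifts of varieties in characteristic $p$.

The coefficients which $p$-adic Hodge theory supplies on a space of arbitrary reduction are the connections $\DdR(\LL)$ attached to de Rham $\ZZ_p$-local systems $\LL$ (\cite{Sch}, \cite{LZ}). If $\LL$ is the cohomology of a smooth projective family, one can apply \cite{GK2} to the total space. In general no family is available, for instance on Shimura varieties of exceptional type. We prove finiteness for all $\LL$, in a strong form.

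Call a connection {\it arithmetic} if it is a successive extension of subquotients of connections $\DdR(\LL)$ with $\LL$ de Rham. We work with Berkovich spaces. For a locally closed subset $T$ of a smooth space, $H^*_{dR}(T,E)$ is the cohomology of the restriction to $T$ of the de Rham complex $\DR(E)$; thus all forms are overconvergent. A bounded complex of sheaves on $\RR^n$ is {\it piecewise linear} if $\RR^n$ is a finite union of polyhedra on which its cohomology sheaves are constant of finite rank.\\

{\bf Theorem A:} (=Theorem \ref{main}) {\it Let $X$ be a separated $K$-analytic space without boundary, $Z\subset X$ a closed analytic subset such that $X-Z$ is smooth, and $E$ an arithmetic connection on $X-Z$. Let $C,C'\subset X$ be compact strictly analytic domains. Let $f_1,\ldots,f_n\in\cO(X)$ have no zeros outside $Z$, let $\trop=(v(f_1),\ldots,v(f_n))$, and let $\Pi\subset\RR^n$ be a locally closed finite union of polyhedra. Put
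$$T=\{x\in C-(C'\cup Z)\ |\ \trop(x)\in\Pi\}.$$
Then $R\,\trop_*(\DR(E)|_T)$ is piecewise linear. In particular $H^*_{dR}(T,E)$ is finite dimensional.}\\

For $n=0$ and $Z=C'=\emptyset$ this gives the finiteness of $H^*_{dR}(C,\DdR(\LL))$ for every smooth dagger affinoid $C$ and every de Rham local system $\LL$ on a strict neighbourhood of $C$. For $n=0$ and trivial $E$ we recover the theorem of \cite{GK2}. The case $n>0$ controls how the cohomology changes with the radii, in the manner of Huber's results on $\ell$-adic cohomology \cite{Hu}:\\

{\bf Corollary B:} (=Corollary \ref{radii}) {\it In addition let $f\in\cO(X)$ be arbitrary, and put $T_r=\{x\in T\,|\,|f(x)|<r\}$ for $r>0$. There is a finite set $\Lambda\subset\RR_{>0}$ such that $H^*_{dR}(T_r,E)\to H^*_{dR}(T_{r'},E)$ is bijective whenever $r'\le r$ and $[r',r]\cap\Lambda=\emptyset$. The dimension of $H^*_{dR}(T_r,E)$ is bounded independently of $r$.}\\

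The core of the proof is a statement about differential equations, in which neither local systems nor Frobenius structures occur. A strictly semi-stable pair $(W,D)$ comes with a proper map $\tau$ from $(W-D)^{\an}$ to a polyhedron $\Delta$, given by the valuations of local equations of the components of $D$. We call an annulus mapping to $(W-D)^{\an}$ {\it residual} if its reduction is constant (see \ref{resid}).\\

{\bf Theorem C:} (=Theorem \ref{skel}) {\it Let $(W,D)$ be a projective strictly semi-stable pair, $\Delta'\subset\Delta$ an open subset, and $E$ a connection on $\tau^{-1}(\Delta')$ which is unipotent on all residual annuli. Then the cohomology sheaves of $R\tau_*\DR(E)$ are locally constant of finite rank on the intersection of $\Delta'$ with each open face of $\Delta$.}\\

From $p$-adic Hodge theory we take three theorems, stated in section 3. They are the relative local monodromy theorem of Du \cite{Du} (for curves due to Diao, Moon and Yao \cite{DMY}), the pointwise criterion for semi-stability of Guo and Yang \cite{GY}, and the existence of logarithmic extensions proved by Diao, Lan, Liu and Zhu \cite{DLLZ}. We use none of the earlier finiteness theorems quoted above.

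Section 0 fixes conventions. Section 1 contains the analytic tools. The principal one says that the cohomology of a family of unipotent connections on annuli does not change when the annuli shrink; its proof is related to Kedlaya's generization of unipotence \cite[3.4]{Ke2}. In section 2 we deduce that $R\tau_*\DR(E)$ is locally constant along the faces. Finiteness of the stalks then follows from the compactness of restriction maps, as in Kashiwara's constructibility theorem \cite{Ka}. We also check, by Dwork's trick, that logarithmic $F$-isocrystals satisfy the hypothesis of Theorem C. In section 3 we reduce Theorem A to Theorem C. As in \cite{GK2}, de Jong's theorem for pairs \cite{dJ} serves to describe the given set by the components of a normal crossings divisor. A trace map for $\cD$-modules brings the result down from the alteration, so that no induction on the dimension is needed.

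\addtocounter{section}{-1}
\section{Analytic spaces}

\para Analytic spaces are separated strictly $K$-analytic spaces in the sense of \cite{Be2}, and analytic domains are strict. A smooth analytic space has no boundary, whereas a smooth {\it rigid} space may have one. A {\it connection} is a vector bundle with an integrable connection. Connections form an abelian category, in which pull-back is exact.

Let $E$ be a connection on a smooth analytic space $Y$. We regard $\DR(E)=E\otimes\Omega^{\bullet}_Y$ as a complex of sheaves on the topological space $Y$, and for locally closed $T\subset Y$ we put $H^*_{dR}(T,E)=H^*(T,\DR(E)|_T)$. If $T$ is an affinoid domain, this is the cohomology of the complex of overconvergent forms. Hence, if $T$ is a locally finite union of affinoid domains, it is the de Rham cohomology of the dagger space $T$ in the sense of \cite{GK1}.

For a connection on a smooth rigid space $B$ we write $\HH^*(B,E)$ for de Rham cohomology formed with the usual structure sheaf. For open $\sigma$-compact $T\subset Y$ one has $H^*_{dR}(T,E)=\HH^*(T,E)$, by \cite[1.3.6]{Be2}. If $I\subset\RR$ is a bounded interval with rational end points, $A(I)$ is the annulus $\{v(x)\in I\}$.

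\para\label{germ} By \cite[3.4.1]{Be2}, the finite \'etale covers of a germ $(X,x)$ correspond to the finite \'etale algebras over the completed residue field $\cH(x)$. So two spaces \'etale over $X$ are isomorphic over $X$ near given points above $x$ as soon as these points have isomorphic residue fields over $\cH(x)$.

It follows that if $t:Y\to\mathbb{A}^{d,\an}$ is \'etale, then each $y\in Y$ has a neighbourhood which is isomorphic over $\mathbb{A}^{d,\an}$ to an open subset of $S^{\an}$, with $S$ a connected affine scheme \'etale over $\mathbb{A}^d_K$. Indeed, the residue field of the scheme point below $t(y)$ is dense in $\cH(t(y))$. By Krasner's lemma the extension $\cH(y)$ is therefore defined by a monic polynomial over this residue field, and a lift of the polynomial defines $S$.

\para\label{pl} A {\it polyhedron} in $\RR^n$ is a set defined by finitely many affine inequalities, strict or not. Piecewise linear complexes of sheaves of $K$-vector spaces form a triangulated category, closed under direct summands. They are preserved by $R\lambda_*$ for linear maps $\lambda$, and by $Ri_*i^{-1}$ if $i$ is the inclusion of a locally closed finite union of polyhedra. See \cite{KS2}.

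\section{Connections}

The first lemma is standard (compare \cite[3.2]{Ke2}). It holds over any complete extension of $\QQ_p$. We denote by ${\bf D}^m(\epsilon)$ the closed polydisk of radius $\epsilon$, with coordinates $t_1,\ldots,t_m$.

\begin{lem}\label{fuchs} Let $B$ be a smooth affinoid rigid space. Let $\bar E$ be a vector bundle on $B\times{\bf D}^m(\epsilon)$, free along $B\times\{0\}$, with an integrable connection which has logarithmic poles and nilpotent residues along the divisors $t_i=0$. After decreasing $\epsilon$, there are a connection $(E_0,\nabla_0)$ on $B$ and commuting nilpotent horizontal endomorphisms $N_i$ of $E_0$ such that
$$(\bar E,\nabla)\cong\Big(\mathrm{pr}^*E_0,\ \mathrm{pr}^*\nabla_0+\sum_iN_i\frac{dt_i}{t_i}\Big).$$
In particular $\bar E$ is a successive extension of pull-backs of subquotients of $E_0$.
\end{lem}

\pf We may assume that $\bar E$ is free, of rank $r$. Put $\delta=\sum_it_i\partial/\partial t_i$ and $\Theta=\nabla(\delta)$. In a basis, $\Theta=\delta+\sum_{l\ge0}A_l$, where the matrix $A_l$ is homogeneous of degree $l$ in $t$. The matrix $N=A_0$ is a sum of commuting nilpotent residues, so $N^r=0$. Define $G_0=1$ and
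$$(n+\mathrm{ad}\,N)G_n=-\sum_{l=1}^nA_lG_{n-l}\qquad(n\ge1).$$
Since $\|(n+\mathrm{ad}\,N)^{-1}\|\le c|n|^{-2r}$, we get $\|G_n\|\le c_1^n|n!|^{-2r}\le c_2^n$. So for smaller $\epsilon$ the series $\sum G_n$ converges to an invertible matrix. It gives a basis in which $\Theta=\delta+N$.

The $\cO(B)$-span $E_0$ of this basis is the kernel of $\Theta^r$. Hence it is stable under the $\nabla(t_i\partial/\partial t_i)$ and under $\nabla(\partial)$ for vector fields $\partial$ on $B$, as these commute with $\Theta$. This gives the isomorphism. For the last assertion, filter $E_0$ by the powers of the ideal $(N_1,\ldots,N_m)$.

\para\label{unip} A {\it test field} is a complete discretely valued extension $H$ of $K$ with perfect residue field. Every complete discretely valued extension of $K$ embeds isometrically into a test field. A connection on an annulus over $H$ is {\it unipotent} if it is a successive extension of trivial connections. This property passes to subquotients and extensions.

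Let $I$ be open, and let $E$ be a connection of rank at most $r$ on $A(I)_H$ which is unipotent on every closed subannulus. Put $\theta=\nabla(x\frac{d}{dx})$ and $V=\mathrm{Ker}(\theta^r)$, and let $N$ be the restriction of $\theta$ to $V$. Then $E=V\otimes_H\cO$. Thus the sections of $E$ are the convergent series $m=\sum_{n\in\ZZ}m_nx^n$ with $m_n\in V$, and
$$\theta m=\sum_n(n+N)m_nx^n.$$
On the interior of a closed subannulus this follows by induction on the rank: the series $\sum_{n\ne0}(n+N)^{-1}m_nx^n$ converges there, so every extension class is represented by an element of $V$. The formula for $\theta$ shows that $V$ does not change when the annulus shrinks, whence the assertion on $A(I)_H$.

\begin{pro}\label{annuli} Let $B$ be a separated smooth rigid space, $I'\subset I$ non-empty open intervals, and $E$ a connection on $B\times A(I)$. Suppose that for every test field $H$ and every $y\in B(H)$ the fibre $E_y$ is unipotent on every closed subannulus of $A(I)_H$. Then the restriction map
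$$\HH^*(B\times A(I),E)\to\HH^*(B\times A(I'),E)$$
is bijective.
\end{pro}

\pf (i) By the \v Cech spectral sequence we may assume that $B$ is affinoid and that $E$ has constant rank $r\ge1$. Both spaces are then quasi-Stein, so cohomology is computed by global sections \cite{Ki}. Let $M(I)=\Gamma(B\times A(I),E)$, a Fr\'echet space, with the $\cO(B)$-linear operator $\theta=\nabla(x\partial/\partial x)$. Filter the de Rham complex by the degree in the differentials of $B$. The graded pieces are the tensor products of $[M(I)\stackrel{\theta}{\to}M(I)]$ with the projective modules $\Omega^q(B)$. So it suffices to show that
\begin{gather}[M(I)\stackrel{\theta}{\to}M(I)]\longrightarrow[M(I')\stackrel{\theta}{\to}M(I')]\tag{1}\end{gather}
is a quasi-isomorphism.

Let $y$ run through the finitely many Shilov points of $B$. By Noether normalization each $\cH(y)$ is discretely valued, and we embed it into a test field $H_y$. Let $M_y(I)$ be the space of sections of $E_y$ on $A(I)_{H_y}$, and let $V_y\subset M_y(I)$ be as in \ref{unip}. For a closed interval $J\subset I$, the map $\cO(B\times A(J))\to\prod_y\cO(A(J)_{H_y})$ is isometric for the supremum norms. These are complete norms, since $B$ is reduced. On $B\times A(J)$ the bundle $E$ is a direct summand of a free one. Therefore
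\begin{gather}M(I)\to\prod_yM_y(I)\tag{2}\end{gather}
is a closed topological embedding. It commutes with $\theta$.

(ii) For $h\ge1$ consider the following polynomials in $\QQ[u]$:
$$q_h=\prod_{n=1}^h\Big(1-\frac{u^2}{n^2}\Big)=\binom{h+u}{h}\binom{h-u}{h},\qquad P_h=1-(1-q_h^r)^r,\qquad G_h=\frac{1-P_h}{u}.$$
We have $P_h\equiv1$ modulo $u^{2r}$, and $P_h\equiv0$ modulo $(u-n)^r$ for $n=\pm1,\ldots,\pm h$. Moreover $P_h$ has degree $e=2hr^2$ and maps $\ZZ$ to $\ZZ$. So for $n\in\ZZ$ the polynomial $P_h(n+u)$ is an integral combination of the $\binom{u}{l}$ with $l\le e$. Since $\binom{u}{l}=\pm\frac{u}{l}\prod_{0<j<l}(1-\frac{u}{j})$ for $l\ge1$, its coefficient of $u^i$ has $p$-adic absolute value at most $e^i$. Consequently, on $V_y$,
$$\|P_h(n+N)\|\le c\,h^r\qquad\mbox{for all }n\in\ZZ,\ h\ge1.$$
Also $\|(n+N)^{-1}\|$ grows at most polynomially as $n\to\pm\infty$. On the other hand, for $m=\sum m_nx^n\in M_y(I)$ the norms of the terms $m_nx^n$ on any closed subannulus decay exponentially. Hence, as $h\to\infty$,
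\begin{gather}P_h(\theta)m\to m_0,\qquad G_h(\theta)m\to\sum_{n\ne0}(n+N)^{-1}m_nx^n.\tag{3}\end{gather}

(iii) By (2) and (3), the operators $P_h(\theta)$ and $G_h(\theta)$ converge pointwise on $M(I)$ to continuous operators $P$ and $G$. These commute with $\theta$ and satisfy
$$P^2=P,\qquad\theta G=G\theta=1-P.$$
The same holds on $M(I')$, compatibly with restriction. Thus $\theta$ is bijective on $\mathrm{Ker}(P)$, and for (1) it remains to show that $PM(I)\to PM(I')$ is bijective.

By (2), both spaces are closed subspaces of $\prod_yV_y$ with the induced topology. So the map is injective with closed image. The image is also dense, because $M(I)\to M(I')$ has dense image \cite{Ki} and $P$ is continuous. This proves the proposition.\\

Next we need a form of the Cartan--Serre argument.

\begin{lem}\label{compact} Let $E$ be a connection on a smooth analytic space $Y$ and let $Y'\subset Y$ be open and relatively compact, with $Y$ and $Y'$ $\sigma$-compact. If $H^i_{dR}(Y,E)\to H^i_{dR}(Y',E)$ is surjective, then $H^i_{dR}(Y',E)$ is finite dimensional.
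\end{lem}

\pf Choose finitely many affinoid domains $U_a\subset\mathrm{Int}(\tilde U_a)$ in $Y$ such that the interiors of the $U_a$ cover the closure of $Y'$. Choose countably many affinoid domains in $Y'$, each contained in some $U_a$, whose interiors cover $Y'$. These three families give \v Cech--de Rham complexes with restriction maps
$$C^{\bullet}(\tilde U)\to C^{\bullet}(U)\to C^{\bullet}(Y').$$
The first two complexes consist of Banach spaces, and the first map is completely continuous. The third consists of Fr\'echet spaces and computes $H^*_{dR}(Y',E)$.

Let $F\subset C^i(\tilde U)$ and $F'\subset C^i(Y')$ be the spaces of cocycles, and $\alpha:F\to F'$ the restriction. By hypothesis, $\alpha+d:F\oplus C^{i-1}(Y')\to F'$ is surjective, hence open. Since $\alpha$ factors through a completely continuous map of Banach spaces, we can write $\alpha=\sum_n\lambda_n(.)z_n$, with linear forms $\lambda_n$ of norm at most $1$ and with $z_n\to0$ in $F'$. By openness, $z_n=\alpha(a_n)+db_n$ with $a_n\to0$ and $b_n\to0$.

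The endomorphism $\beta=\sum_n\lambda_n(.)a_n$ of $F$ is completely continuous, and $\alpha\circ(1-\beta)=d\circ\sum_n\lambda_n(.)b_n$. So $H^i_{dR}(Y',E)$ is a quotient of $F/(1-\beta)F$, which is finite dimensional by \cite{Se}.

\begin{pro}\label{trace} Let $\phi:S'\to S$ be a projective, surjective, generically finite morphism of connected smooth $K$-varieties. Let $E$ be a connection on an open subset $O\subset S^{\an}$. Then $\DR(E)$ is a direct summand of $R\phi^{\an}_*\DR(\phi^*E)$ in the derived category of sheaves of $K$-vector spaces on $O$.
\end{pro}

\pf Let $d=\dim S$. The complex $\Omega^{\bullet}_S\otimes_{\cO_S}\cD_S$ of right $\cD_S$-modules is a locally free resolution of $\omega_S[-d]$, and
$$R\phi_*(\Omega^{\bullet}_{S'}\otimes_{\phi^{-1}\cO_S}\phi^{-1}\cD_S)=\phi_+\omega_{S'}[-d]$$
is the $\cD$-module direct image. Pull-back of forms gives a morphism $\omega_S\to\phi_+\omega_{S'}$. As $\phi$ is proper, there is also the trace $\phi_+\omega_{S'}\to\omega_S$, see \cite[2.7]{HTT}. The composite is an endomorphism of the line bundle $\omega_S$. It equals $\deg\phi$ on the dense open set over which $\phi$ is finite \'etale, hence everywhere. So $\omega_S$ is a direct summand of $\phi_+\omega_{S'}$.

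Let $\iota:O\to S$ be the canonical map. Then $E$ is a left $\iota^{-1}\cD_S$-module, and we apply the functor $\Phi=\iota^{-1}(.)\otimes^{\bf L}_{\iota^{-1}\cD_S}E$. We have $\Phi(\omega_S[-d])=\DR(E)$, and there is a natural morphism
$$\Phi(\phi_+\omega_{S'}[-d])\to R\phi^{\an}_*\DR(\phi^*E)$$
which respects the filtrations by the degree of forms. By the projection formula, on the graded pieces it is the map
$$\iota^{-1}R\phi_*\Omega^q_{S'}\otimes^{\bf L}_{\iota^{-1}\cO_S}E\to R\phi^{\an}_*(\Omega^q_{S'^{\an}}\otimes\phi^*E).$$
This is an isomorphism by GAGA \cite[3.4]{Be1}, because $E$ is locally free.

\section{De Rham cohomology over the skeleton of a semi-stable pair}

\para\label{pair} Let $\pi$ be a uniformizer of $\cO_K$ and $k$ the residue field. Let $(W,D)$ be a projective strictly semi-stable pair over $\cO_K$ in the sense of \cite{dJ}, of relative dimension $d$. The divisor $D$ contains the special fibre. Let $D_j$, $j\in J$, be its irreducible components, and let $J_v\subset J$ index those in the special fibre.

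A {\it chart} is an affine open subset $\mathfrak{U}$ of the formal completion $\hat W$, together with an \'etale morphism
$$\mathfrak{U}\to\mathfrak{U}_0=\Spf(\cO_K\langle x_0,\ldots,x_d\rangle/(x_0\cdots x_r-\pi)),$$
with the following property. For some $s\ge r$ the functions $x_0,\ldots,x_s$ are equations on $\mathfrak{U}$ for distinct components of $D$, of which exactly the first $r+1$ lie in the special fibre, and no other component meets $\mathfrak{U}$. Finitely many charts cover $\hat W$, and an affine open subset of a chart is a chart.

Let $v_j:W_K^{\an}\to[0,\infty]$ be given, on the generic fibre of each chart, by the valuation of an equation for $D_j$. This is a well defined continuous function. As $W_K^{\an}$ is compact, we get a proper map
$$\tau=(v_j)_{j\in J}:(W-D)^{\an}\to\Delta=\Big\{\rho\in\RR_{\ge0}^J\ \Big|\ \sum_{j\in J_v}\rho_j=v(\pi)\Big\}.$$
It factors through the skeleton of $(W,D)$ in the sense of \cite{GRW}. An {\it open face} of $\Delta$ is a set on which the support $\{j\,|\,\rho_j>0\}$ is prescribed.

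\para\label{resid} Let $H$ be a test field with residue field $\kappa$, and let $\Omega$ be a closed annulus over $H$. A morphism $g:\Omega\to W_K^{\an}$ over $K$ is a {\it residual annulus} if its image lies in the generic fibre of an affine open $\Spf(A)\subset\hat W$, and there is a ring homomorphism $\xi:A\to\kappa$ such that
$$|g^*a-[\xi(a)]|<1\quad\mbox{on }\Omega,\quad\mbox{for all }a\in A.$$
Here $[.]$ is the Teichm\"uller lift. A connection $E$ on a subspace of $W_K^{\an}$ is {\it unipotent on all residual annuli} if $g^*E$ is unipotent for every such $g$ with image in that subspace.

Now fix $i\in J_v$ and $j\in J-\{i\}$. The coordinates $\rho_l$, $l\ne i$, identify $\{\rho\in\Delta\,|\,\rho_i>0\}$ with an open subset of $\RR_{\ge0}^{J-\{i\}}$. A {\it box} is a subset $N\times I$ of this open set, where $I\subset(0,\infty)$ is an open interval for the coordinate $\rho_j$, and $N$ is a product of relatively open intervals of $[0,\infty)$ for the other coordinates. All intervals are bounded, with rational end points.

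\begin{lem}\label{product} Let $N\times I$ be a box and $\mathfrak{U}$ a chart. There are a separated smooth rigid space $B$, possibly empty, and an isomorphism
$$\tau^{-1}(N\times I)\cap\mathfrak{U}_K\cong B\times A(I)$$
under which $v_j$ becomes the valuation of the coordinate of $A(I)$. For each test field $H$ and each $y\in B(H)$, the closed subannuli of $\{y\}\times A(I)_H$ are residual.
\end{lem}

\pf If $D_i$ or $D_j$ does not meet $\mathfrak{U}$, the left hand side is empty. Otherwise we may assume that they have the equations $x_0$ and $x_e$. The subscheme $Y_0=V(x_0,x_e)$ of $\mathfrak{U}_0$ is the affine space $\mathbb{A}^{d-1}_k$ with coordinates $x_l$, $l\ne0,e$. Its preimage $Y$ in $\mathfrak{U}$ is \'etale over it. Lift $Y$ to an affine formal scheme $\mathfrak{Y}$ \'etale over $\hat{\mathbb{A}}^{d-1}_{\cO_K}$, and put $\mathfrak{U}'=\mathfrak{U}_0\times_{\hat{\mathbb{A}}^{d-1}}\mathfrak{Y}$.

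Both $\mathfrak{U}$ and $\mathfrak{U}'$ are \'etale over $\mathfrak{U}_0$, and both restrict to $Y$ over $Y_0$. So their completions along $Y$ are isomorphic over $\mathfrak{U}_0$. Hence so are the tubes of $Y$ in their generic fibres \cite[1.3]{Be3}:
$$]Y[_{\mathfrak{U}}\ \cong\{(y,x_0,x_e)\ |\ y\in\mathfrak{Y}_K,\ |x_0|<1,\ |x_e|<1,\ x_0\cdots x_r=\pi\}.$$
The set $\tau^{-1}(N\times I)\cap\mathfrak{U}_K$ lies in this tube. The conditions imposed by $N$ involve only $y$, and they define an admissible open subset $B\subset\mathfrak{Y}_K$. For $y\in B$ and $v(x_e)\in I$ we have $v(x_1\cdots x_r)<v(\pi)$, since $\rho_i>0$ on the box. So $x_0=\pi/(x_1\cdots x_r)$ is determined and satisfies $|x_0|<1$. This gives the isomorphism.

In the completion along $Y$, every $a\in\cO(\mathfrak{U})$ is congruent modulo $(x_0,x_e)$ to some $b\in\cO(\mathfrak{Y})$. Then $|a-b(y)|<1$ on $\{y\}\times A(I)_H$, which proves the last assertion.

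\begin{thm}\label{skel} Let $\Delta'\subset\Delta$ be open, and let $E$ be a connection on $\tau^{-1}(\Delta')$ which is unipotent on all residual annuli. Then the cohomology sheaves of $\cK=R\tau_*\DR(E)$ are locally constant of finite rank on the intersection of $\Delta'$ with each open face of $\Delta$.
\end{thm}

\pf Note that $\cK$ is bounded, as $W_K^{\an}$ has finite cohomological dimension.

(i) Let $N\times I'\subset N\times I$ be non-empty boxes in $\Delta'$. Cover $\hat W$ by finitely many charts; their intersections are again charts. By \ref{product}, Proposition \ref{annuli} applies on each of these intersections. The \v Cech spectral sequence then shows that
$$H^*(N\times I,\cK)\to H^*(N\times I',\cK)$$
is bijective.

(ii) Let $F$ be an open face, and choose $i\in J_v$ in its support. The $\rho_j$, for $j\ne i$ in the support, are coordinates on $F$. Let $\sigma\subset F\cap\Delta'$ be a compact segment parallel to the $\rho_j$-axis, and let $\rho\in\sigma$. Both $\sigma$ and $\rho$ have fundamental systems of neighbourhoods in $\Delta'$ consisting of boxes. Passing to the limit in (i) gives $R\Gamma(\sigma,\cK)\cong\cK_{\rho}$.

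Let $Q\subset F\cap\Delta'$ be a product of compact intervals, and write $Q=Q_1\times[a,b]$. By proper base change for $Q\to Q_1$ and the case of segments, $R\Gamma(Q,\cK)\to R\Gamma(Q_1\times\{c\},\cK)$ is an isomorphism for each $c\in[a,b]$. By induction, $R\Gamma(Q,\cK)\to\cK_{\rho}$ is an isomorphism for every $\rho\in Q$. So $\cK|_Q$ is constant, and the cohomology sheaves of $\cK$ are locally constant on $F\cap\Delta'$.

(iii) Fix $\rho\in\Delta'$. Let $U_{\delta}$ be the intersection of $\Delta$ with the open cube of radius $\delta$ around $\rho$ in $\RR^J$. Take $\delta$ smaller than all non-zero coordinates of $\rho$, and such that $U_{\delta}\subset\Delta'$. For $\rho'\in U_{\delta}-\{\rho\}$ the half open segment $(\rho,\rho']$ lies in a single open face. So by (ii) the extension by zero of $\cK|_{U_{\delta}}$ to the cube is locally constant on the open rays issuing from $\rho$. Under a radial homeomorphism of the cube with $\RR^J$ it becomes a conic complex. Hence $R\Gamma(U_{\delta},\cK)\to\cK_{\rho}$ is an isomorphism, by \cite[3.7.5]{KS1}.

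The same holds for $\delta/2$. Thus both maps in
$$H^q_{dR}(\tau^{-1}(U_{\delta}),E)\to H^q_{dR}(\tau^{-1}(U_{\delta/2}),E)\to H^q(\cK_{\rho})$$
are bijective. As $\tau$ is proper, the two open sets are $\sigma$-compact and the second is relatively compact in the first. By \ref{compact}, $H^q(\cK_{\rho})$ is finite dimensional.

\para\label{isoc} Let $\mathfrak{V}\subset\hat W$ be open. Give it the log structure $M$ defined by the special fibre, and let $\mathfrak{V}_1$ be its reduction modulo $p$. By a {\it logarithmic $F$-isocrystal} on $\mathfrak{V}$ we mean a finite locally free isocrystal $\cE$ on the absolute log crystalline site of $(\mathfrak{V}_1,M)$, with an isomorphism $\mathrm{Frob}^*\cE\cong\cE$; see \cite{DLMS}. Its value on a $p$-adically complete logarithmic divided power thickening $\Spf(R)$ is a finite projective $R[1/p]$-module $\cE(R)$ with a connection, compatibly with morphisms of thickenings. The value on $\mathfrak{V}$ itself is a connection $\cE_K$ on $\mathfrak{V}_K$.

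\begin{pro}\label{dwork} The connection $\cE_K$ is unipotent on all residual annuli.
\end{pro}

\pf Let $g:\Omega\to\mathfrak{V}_K$ and $\xi:A\to\kappa$ be as in \ref{resid}. The reduction of $g(\Omega)$ is the single point $\mathrm{Ker}(\xi)$. So we may assume that $\Spf(A)$ is a chart in $\mathfrak{V}$. Let $z_1,\ldots,z_m$ be those among $x_0,\ldots,x_r$ which $\xi$ annihilates. Let $R$ be the ring of power bounded functions on $\Omega$. We give $\Spf(R)$ and $\Spec(\kappa)$ the log structures pulled back from $M$.

(i) Let $R_0$ be the $p$-adic completion of the divided power polynomial ring in $t_1,\ldots,t_m$ over the Witt ring $W(\kappa)$, with the log structure defined by the $t_i$. It is a thickening of the log point $\Spec(\kappa)$, with $t_i$ lifting the section $z_i$ of the log structure. It has the Frobenius lift which is the usual $\sigma$ on $W(\kappa)$ and sends $t_i$ to $t_i^p$. So $\cE(R_0)$ has a logarithmic connection and a compatible Frobenius $\varphi$.

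On the fibre at $t=0$ the map $\varphi$ is bijective and the residues satisfy $N_i\varphi=p\varphi N_i$. Hence they are nilpotent. The ring $R_0$ maps to the ring of functions on ${\bf D}^m(|p|)$ over $W(\kappa)[1/p]$. We apply \ref{fuchs} there, with $B$ a point; its proof uses nilpotence only at $t=0$. We find that on some ${\bf D}^m(\epsilon)$ the connection $\cE(R_0)$ is a successive extension of trivial ones.

(ii) The ring $A/p$ is finitely generated, and the elements $g^*a-[\xi(a)]$ of $R$ are topologically nilpotent. So for all large $n$ we have
$$(g^*a)^{p^n}\equiv[\xi(a)]^{p^n}\mod pR\qquad(a\in A).$$
This says that the composite of $\Spec(R/p)\to\mathfrak{V}_1$ with $\mathrm{Frob}^n$ factors through $\Spec(\kappa)$. It does so as a morphism of log schemes, because $\Spec(\kappa)\to\mathfrak{V}_1$ is strict. The factorization lifts to the morphism of thickenings given by
$$\psi:R_0\to R,\qquad\psi|_{W(\kappa)}=\sigma^n,\qquad\psi(t_i)=(g^*z_i)^{p^n}\in pR.$$
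Therefore we have horizontal isomorphisms
$$g^*\cE_K=\cE(R)\cong(\mathrm{Frob}^{n*}\cE)(R)\cong\psi^*\cE(R_0).$$
For large $n$ we have $|\psi(t_i)|\le\epsilon$ on $\Omega$. By (i), $g^*\cE_K$ is unipotent.

\section{The constructibility theorem}

\para Local systems are \'etale $\ZZ_p$-local systems on the associated rigid spaces. For de Rham local systems and the connection $\DdR(\LL)$ we refer to \cite{Sch} and \cite{LZ}. Both notions are compatible with direct sums and with pull-back \cite[Theorem 3.9]{LZ}. So an arithmetic connection is a successive extension of subquotients of a single $\DdR(\LL)$, and its pull-backs are arithmetic. We call $\LL$ {\it pointwise semi-stable} if its stalk at every classical point is a semi-stable Galois representation. These are the three results which we quote.

\begin{thm}\label{du} {\rm(\cite[Theorem 1.4]{Du})} Let $\LL$ be a de Rham local system on a smooth rigid space. Every point of the associated adic space has an open neighbourhood with a finite \'etale surjective cover on which $\LL$ is pointwise semi-stable.
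\end{thm}

\begin{thm}\label{gy} Let $\mathfrak{V}$ be as in \ref{isoc}, and let $\LL$ be a pointwise semi-stable local system on $\mathfrak{V}_K$. Then $\DdR(\LL)\cong\cE_K$ for a logarithmic $F$-isocrystal $\cE$ on $\mathfrak{V}$.
\end{thm}

Indeed, by \cite[Theorem 1.1]{GY} the local system is semi-stable with respect to $\mathfrak{V}$, that is, associated with such an $\cE$. For the identification of $\cE_K$ with $\DdR(\LL)$ see \cite[section 3]{DLMS} and \cite[section 4]{DDY}.

\begin{thm}\label{log} {\rm(\cite[Theorem 3.2.7]{DLLZ} with \cite[Corollary 6.3.4]{DLLZ0})} Let $Z$ be a normal crossings divisor on a smooth rigid space $X$, and let $\LL$ be a de Rham local system on $X-Z$. Then $\DdR(\LL)$ extends to a vector bundle on $X$ with a logarithmic connection whose residues have their eigenvalues in $\QQ\cap[0,1)$.
\end{thm}

We need \ref{du} with neighbourhoods in the Berkovich topology.

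\begin{lem}\label{wide} Let $\LL$ be a de Rham local system on a smooth analytic space $X$, and let $x\in X$. There are an open neighbourhood $O$ of $x$ and a finite \'etale surjection $O'\to O$, with a single point above $x$, such that $\LL$ is pointwise semi-stable on $O'$.
\end{lem}

\pf By \ref{du} and quasi-compactness, an affinoid neighbourhood of $x$ is a finite union of affinoid domains $U_a$ having finite \'etale surjective covers $Y_a\to U_a$ on which $\LL$ is pointwise semi-stable. The $U_a$ are closed, so those which contain $x$ still cover a neighbourhood of $x$. Discard the others.

Choose points $y_a\in Y_a$ above $x$, and a finite field extension of $\cH(x)$ containing all the $\cH(y_a)$. By \ref{germ} it defines a finite \'etale surjection $O'\to O$ with one point above $x$. Apply \ref{germ} to the germs $(U_a,x)$. After shrinking $O$, the $U_a$ cover $O$ and each $O'\times_XU_a$ maps to $Y_a$ over $U_a$. So the stalk of $\LL$ at any classical point of $O'$ is a restriction of a semi-stable representation.

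\begin{lem}\label{local} Let $X$ be smooth, $Z\subset X$ a strict normal crossings divisor, $E$ an arithmetic connection on $X-Z$, and let $f_1,\ldots,f_n\in\cO(X)$ have no zeros outside $Z$. Every $x\in X$ has an open neighbourhood $O$ with a finite surjection $g:O'\to O$, \'etale over $O-Z$, such that:\\
(a) $O'$ is an open subset of $S^{\an}$ for a connected smooth affine $K$-variety $S$. There are non-zero $h,h_1,\ldots,h_n\in\cO(S)$ such that $g^{-1}(Z)$ is the zero set of $h$ in $O'$ and $|g^*f_i|=|h_i|$ on $O'$.\\
(b) There is a pointwise semi-stable de Rham local system $\LL'$ on all of $O'$ such that $g^*E$ is a successive extension of subquotients of the restriction of $\DdR(\LL')$ to $O'-g^{-1}(Z)$.
\end{lem}

\pf Each cover below is finite with a single point above $x$. So the preimages of the neighbourhoods of $x$ form a fundamental system of neighbourhoods of that point, and we may shrink freely upstairs. Let $E$ be a successive extension of subquotients of $\DdR(\LL)$.

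(i) Choose \'etale coordinates $t_1,\ldots,t_d$ near $x$ such that $t_1,\ldots,t_m$ vanish at $x$ and $Z=\{t_1\cdots t_m=0\}$. Let $B=\{t_1=\ldots=t_m=0\}$. By \ref{germ}, $X$ is isomorphic to $B\times\mathbb{A}^{m,\an}$ near $x$, compatibly with the $t_i$. Extend $\DdR(\LL)$ to a bundle $\bar E$ as in \ref{log}. After pulling back along $t_i\mapsto t_i^e$ for $i\le m$, with $e$ suitable, the eigenvalues of the residues are non-negative integers.

We make them zero by shearing. If $a>0$ is the largest eigenvalue along $t_i=0$, replace $\bar E$ by the preimage in $t_i^{-1}\bar E$ of the generalized $(a-1)$-eigenspace of the residue on $t_i^{-1}\bar E/\bar E$. This is again a bundle with logarithmic connection. The eigenvalue $a$ has become $a-1$, and the others are unchanged. Repeat until all residues are nilpotent.

Now \ref{fuchs} applies on a small affinoid neighbourhood of $x$ in $B$, and gives a connection $E_0$ there. For small $c\in(K^*)^m$, the restriction of $\bar E$ to the slice $t=c$ is isomorphic to $E_0$. This slice avoids $Z$. So $E_0\cong\DdR(\LL_0)$, where $\LL_0$ is the restriction of $\LL$ to the slice. Put $\LL'=\mathrm{pr}^*\LL_0$, a de Rham local system on a full neighbourhood of $x$. By \ref{fuchs}, outside $Z$ the connection $\DdR(\LL)$ is a successive extension of subquotients of $\DdR(\LL')$, and hence so is $E$. Applying \ref{wide} to $\LL'$ gives (b).

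(ii) The resulting space $O'$ has \'etale coordinates $t_1,\ldots,t_d$ such that $g^{-1}(Z)$ is the zero set of $h=t_1\cdots t_m$. By \ref{germ} we may assume that it is open in $S^{\an}$, with $S$ \'etale over $\mathbb{A}^d_K$. Let $x'$ be the point above $x$. In the regular local ring at $x'$, the function $g^*f_i$ divides a power of $h$. So it is a unit $u_i$ times a monomial in $t_1,\ldots,t_m$. After shrinking $S$ there are $a_i\in\cO(S)$ with $|u_i-a_i|<|u_i|$ at $x'$, hence near $x'$. Let $h_i$ be $a_i$ times the monomial. This gives (a).

\begin{thm}\label{main} Let $X$ be an analytic space without boundary, $Z\subset X$ a closed analytic subset such that $X-Z$ is smooth, and $E$ an arithmetic connection on $X-Z$. Let $C,C'\subset X$ be compact analytic domains. Let $f_1,\ldots,f_n\in\cO(X)$ have no zeros outside $Z$, let $\trop=(v(f_i))_i$, and let $\Pi\subset\RR^n$ be a locally closed finite union of polyhedra. For
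$$T=\{x\in C-(C'\cup Z)\ |\ \trop(x)\in\Pi\}$$
the complex $R\,\trop_*(\DR(E)|_T)$ is piecewise linear, and $H^*_{dR}(T,E)$ is finite dimensional.
\end{thm}

\pf The second assertion follows from the first by taking the direct image to a point. We may always replace $C'$ by $C\cap C'$.

(i) Suppose that $C$ is a finite union of compact analytic domains $C_a$. The \v Cech resolution for the closed covering of $T$ by the $T\cap C_a$ reduces the assertion for $C$ to the assertion for the intersections of the $C_a$. So it suffices to find, for each $x\in X$, an open neighbourhood such that the theorem holds for all $C$ contained in it.

In particular we may assume that $C$ lies in the interior of an affinoid domain $U$. Apply resolution of singularities \cite{Te} to the reduced Zariski closure of $U-Z$. We get a projective morphism from a regular space to $U$ which is an isomorphism over $U-Z$, and under which the preimage of $Z$ is a strict normal crossings divisor. Replace $X$ by the preimage of the interior of $U$, and pull back all data. This changes neither $T$ nor $\DR(E)|_T$.

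Localizing again, we may assume that $C\subset O$, with $g:O'\to O$ as in \ref{local}. Over $O-Z$, the trace of the finite \'etale map $g$ makes $\DR(E)$ a direct summand of $Rg_*\DR(g^*E)$. So by proper base change and \ref{pl} we may replace $X$ by $O'$. From now on $X$ is open in $S^{\an}$, and we have $h$, $h_i$ and $\LL'$ as in \ref{local}.

(ii) Choose a compact analytic domain $V\subset X$ which is a neighbourhood of $C$. Choose an integral projective flat $\cO_K$-scheme $Y$ whose generic fibre contains $S$ as a dense open subscheme. After blowing up ideals supported in $Y_k$, we may assume that $V$, $C$ and $C'$ are the preimages of open subsets of $Y_k$ under reduction \cite[4.4]{BL}. After further such blowing ups, the complements of these three open subsets in $Y_k$ are supports of Cartier divisors on $Y$.

Let $\Gamma\subset Y$ be the complement of the open subscheme $\{hh_1\cdots h_n\ne0\}$ of $S$. Then $Y_k\subset\Gamma$ and $\Gamma_K^{\an}\cap X=Z$. By \cite[6.5]{dJ} there are a finite extension $K'$ of $K$ and an alteration $\phi:W\to Y$ such that $W$ and $D=\phi^{-1}(\Gamma)_{red}$ form a projective strictly semi-stable pair over $\cO_{K'}$. We use the notation of section 2, over $K'$, and write $\phi$ also for the analytic map.

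The preimage in $W$ of each of the three divisors is a union of components of the special fibre. Hence there are subsets $J_C$ and $J_{C'}$ of $J_v$ with
$$\phi^{-1}(C)=\{v_j=0\mbox{ for all }j\in J_C\},\qquad\phi^{-1}(C')=\{v_j=0\mbox{ for all }j\in J_{C'}\}.$$
Let $F$ and $F'$ be the closed faces of $\Delta$ defined by the same conditions. The divisor of $\phi^*h_i$ on $W$ is supported in $D$, so $v(\phi^*h_i)$ is an integral linear combination of the $v_j$. Thus there is a linear map $\lambda:\RR^J\to\RR^n$ with $\trop\circ\phi=\lambda\circ\tau$ on $\phi^{-1}(X-Z)$. Consequently
$$\phi^{-1}(T)=\tau^{-1}(\Sigma),\qquad\mbox{where }\Sigma=(F-F')\cap\lambda^{-1}(\Pi).$$

(iii) The space $W_{K'}^{\an}$ is compact, and $\phi^{-1}(V)$ is a neighbourhood of the zero set of $\sum_{j\in J_C}v_j$. So for small $\epsilon>0$ the open neighbourhood
$$\Delta'=\Big\{\rho\in\Delta\ \Big|\ \sum_{j\in J_C}\rho_j<\epsilon\Big\}$$
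of $F$ satisfies $\tau^{-1}(\Delta')\subset\phi^{-1}(V-Z)$.

Now $\phi^{-1}(V)$ is the generic fibre of an open formal subscheme of $\hat W$, and $\phi^*\LL'$ is pointwise semi-stable on it. By \ref{gy} and \ref{dwork}, the connection $\phi^*\DdR(\LL')$ on $\phi^{-1}(V)$ is unipotent on all residual annuli. By \ref{local}(b), so is the connection $\phi^*E$ on $\tau^{-1}(\Delta')$. Theorem \ref{skel} therefore applies to $\cK=R\tau_*\DR(\phi^*E)$ on $\Delta'$. The open faces contained in $F$ are convex, so the extension by zero of $\cK|_F$ to $\RR^J$ is piecewise linear.

Let $i:\Sigma\to\RR^J$ be the inclusion. By proper base change for $\tau$,
$$R(\trop\circ\phi)_*\big(\DR(\phi^*E)|_{\phi^{-1}(T)}\big)\cong R\lambda_*Ri_*(\cK|_{\Sigma}).$$
This complex is piecewise linear by \ref{pl}. Finally, apply \ref{trace} to $\phi^{-1}(S)\to S$ and the open set $X-Z$, and use proper base change for $\phi$. It shows that $R\,\trop_*(\DR(E)|_T)$ is a direct summand of the complex above. The theorem follows.

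\begin{cor}\label{radii} In \ref{main}, let $f\in\cO(X)$ and put $T_r=\{x\in T\,|\,|f(x)|<r\}$ for $r>0$. There is a finite set $\Lambda\subset\RR_{>0}$ such that $H^*_{dR}(T_r,E)\to H^*_{dR}(T_{r'},E)$ is bijective whenever $r'\le r$ and $[r',r]\cap\Lambda=\emptyset$. The dimension of $H^*_{dR}(T_r,E)$ is bounded independently of $r$.
\end{cor}

\pf Let $T^*$ and $T^*_r$ be the complements of $\{f=0\}$ in $T$ and $T_r$. Apply \ref{main} with $Z\cup\{f=0\}$ and the functions $f_1,\ldots,f_n,f$, and project to the last coordinate. We find that $Rv(f)_*(\DR(E)|_{T^*})$ is piecewise linear on $\RR$, hence locally constant outside a finite set. Let $\Lambda$ be the corresponding set of radii. Then the $H^*_{dR}(T^*_r,E)$ are finite dimensional, and restriction from $T^*_r$ to $T^*_{r'}$ is bijective on cohomology if $[r',r]\cap\Lambda=\emptyset$.

The open subsets $T_{r'}$ and $T^*_r$ cover $T_r$, and their intersection is $T^*_{r'}$. So the Mayer--Vietoris sequence gives the first assertion. If $r'\in p^{\QQ}$, then $H^*_{dR}(T_{r'},E)$ is finite dimensional by \ref{main}, with $C'$ enlarged by $C\cap\{|f|\ge r'\}$. The same sequence then gives finiteness for every $r$. By the first assertion only finitely many dimensions occur.

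\end{document}
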